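\documentclass{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\W}{\mathscr W}\newcommand{\OO}{\mathbb O}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}\newcommand{\qq}{\mathbf q}
\newcommand{\dq}{\mathbf d^{(q)}}\newcommand{\aW}{\widehat W}
\newcommand{\cc}{\mathbf c}\newcommand{\ov}{\overline}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\tr}{tr}

\title{Rationality of $\W$-Algebras at Non-Admissible Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

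\begin{abstract}
Drinfeld-Sokolov reduction of a quasi-lisse simple affine vertex algebra at a generic point of its associated variety gives a lisse $\W$-algebra. At admissible levels these are the exceptional $\W$-algebras, which are known to be rational. In simply laced types we decide their rationality at every noncritical level. It is equivalent to semisimplicity of the Zhu algebra, and also to an equality of two nilpotent orbits under covering duality. The equality holds at all integer levels. At fractional levels both rational and non-rational algebras occur.
\end{abstract}
\maketitle

\section{Introduction}

To a simple Lie algebra $\g$, a nilpotent element $f$ and a level $k$ one attaches the $\W$-algebra $\W^k(\g,f)=H_f(V^k(\g))$, where $H_f$ is quantized Drinfeld-Sokolov reduction \cite{KRW}. Kac and Wakimoto \cite{KW08} posed the problem of deciding when its simple quotient $\W_k(\g,f)$ is rational.

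The natural candidates come from the simple affine vertex algebra $L_k(\g)$ and its associated variety $X_k\subset\g$. By \cite{A15}, $H_f(L_k(\g))$ is a quotient of $\W^k(\g,f)$ whose associated variety is the intersection of $X_k$ with the Slodowy slice at $f$. In particular it is nonzero exactly when $f\in X_k$. Suppose $L_k(\g)$ is \emph{quasi-lisse}, i.e., $X_k$ lies in the nilpotent cone, and the orbit $\OO_f$ of $f$ is open in $X_k$. Then $\W_k(\g,f)$ is lisse.

For admissible $k$ this construction yields the exceptional $\W$-algebras. Arakawa \cite{A15b} proved the principal ones rational. Arakawa and van Ekeren \cite{AvE} showed that all of them have semisimple Zhu algebras, and proved rationality in type $A$ and in the simply laced subregular case. McRae \cite{M21} deduced the remaining cases from their semisimplicity theorem.

There are many other quasi-lisse levels, and Adamovi\'c, Dai and Sun have recently listed all of them \cite{ADS}. Arakawa and Moreau \cite{AM} asked whether the resulting $\W$-algebras are rational in the first examples, where $f$ is minimal. Positive answers for some minimal $\W$-algebras are given in \cite{Kaw,CFKLN}, and the minimal and principal cases are studied further in \cite{ACK}. We answer the question for all quasi-lisse levels in simply laced types, whatever the orbit of $f$.

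For $p\geq1$ let $\OO(p)$ be the dense orbit in $\{e\in\g\mid(\ad e)^{2p}=0\}$. If $\g$ is simply laced and $k\neq-h^\vee$, then $L_k(\g)$ is quasi-lisse exactly when $k+h^\vee=p/q>0$ in lowest terms with $\OO(p)$ distinguished \cite[Theorem 1.1, Corollary 1.2]{ADS}. For a nilpotent orbit $\OO$ with neutral element $h$, let $\dq\OO$ be the dense orbit in the associated variety of the maximal ideal of $U(\g)$ with infinitesimal character $h/2q$. This is the covering duality of \cite{GLLS}, normalised as in \cite{SYZ2}.

\begin{mainthm}[Theorem \ref{thm:main}]
Let $\g$ be simply laced and $k=-h^\vee+p/q$ with $p,q\geq1$ coprime. Suppose $L_k(\g)$ is quasi-lisse and $\OO_f$ is open in $X_k$. The following are equivalent.
\begin{enumerate}
\item $\W_k(\g,f)$ is rational.
\item The Zhu algebra of $\W_k(\g,f)$ is semisimple.
\item $\dq\OO_f=\OO(p)$.
\end{enumerate}
\end{mainthm}

We always use the Dynkin conformal vector, so $\W_k(\g,f)$ is $\frac12\Z_{\geq0}$-graded, and modules and Zhu algebras are untwisted. The hypothesis on $f$ can be checked from the map $\dq$ alone (Corollary \ref{cor:support}). For $q=1$ condition (3) is automatic.

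\begin{mainthm}[Theorem \ref{thm:integer}]
Let $\g$ be simply laced, let $k\neq-h^\vee$ be an integer with $L_k(\g)$ quasi-lisse, and let $\OO_f$ be open in $X_k$. Then $\W_k(\g,f)$ is rational and lisse.
\end{mainthm}

For $E_8$ this covers the $22$ negative levels $k=-24$ and $-21\leq k\leq-1$. The element $f$ is minimal at only six of them. Section \ref{sec:examples} also gives rational and non-rational examples at fractional levels with $f$ subregular.

As in \cite{AvE}, we commute the Zhu functor with $H_f$, and prove the required semisimplicity inside a finite $W$-algebra. In \cite{AvE} the input is that the Zhu algebra of $L_k(\g)$ is a product of simple algebras. That rests on admissible weights being regular and dominant, which fails here. We prove semisimplicity only for the traces that the modular transformation produces. The trace function of $\W_k(\g,f)$ is encoded by a distribution $D$ on a real Cartan subalgebra, on which $S$ acts by Fourier transform. If $D$ is bounded, its transform is a measure, and we show that a measure cannot produce a pseudo-trace (Theorem \ref{thm:ordinary}). Results of McRae and of Gainutdinov and Runkel then give rationality. Kazhdan-Lusztig cells show that $D$ is bounded exactly when (3) holds.

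We do not treat non-simply laced types, nor lisse algebras $\W_k(\g,f)$ with $H_f(L_k(\g))=0$, such as those of \cite{ACKLS}.

\section{Nilpotent Orbits and Weyl Group Representations}

From now on $\g$ is simply laced, with Cartan subalgebra $\h$, roots $\Delta$, Weyl group $W$, root lattice $Q$ and weight lattice $P$. We identify $\h$ with $\h^*$ so that $(\alpha,\alpha)=2$. For a polynomial $\varpi$ on $\h$, let $\partial_\varpi$ be the corresponding constant coefficient operator.

Let $\B$ be the flag variety and $\B_e$ the Springer fibre of $e\in\OO$, and put $a(\OO)=\dim\B_e$. We normalise the Springer correspondence so that the principal orbit gives the trivial representation. The representation attached to $(\OO,1)$ occurs once in degree $a(\OO)$ of $\C[\h]$ and in no lower degree. Call this copy $\mathcal H_\OO$. If $H_*(\B)$ is identified with the harmonic polynomials, then cap product becomes differentiation and $\mathcal H_\OO$ is the image of $H_{\rm top}(\B_e)$.

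\begin{lemma}\label{lem:derivative}
If $\OO\subset\ov{\OO'}$, then $\partial_\varpi\pi\neq0$ for some $\varpi\in\mathcal H_{\OO'}$ and $\pi\in\mathcal H_\OO$.
\end{lemma}
\begin{proof}
Let $e\in\OO$. Under the decomposition theorem for the Springer resolution, $\mathcal H_{\OO'}\subset H^*(\B)$ is the summand coming from $IH^0(\ov{\OO'})$. The generator of $IH^0$ is nonzero in every stalk, so $\mathcal H_{\OO'}$ restricts nontrivially to $\B_e$. On the other hand, $H_*(\B_e)$ is generated over $\C[\h]$ by its top degree \cite{Kato}. If $\mathcal H_{\OO'}$ killed $\mathcal H_\OO$, it would therefore pair to zero with all of $H_*(\B_e)$, a contradiction.
\end{proof}

Fix an $\mathfrak{sl}_2$-triple containing $f$, with dominant neutral element $2x_0\in\h$. Let $\g=\bigoplus_{j\in\frac12\Z}\g_j$ be the grading by $\ad x_0$. Put
\[
\g'=\bigoplus_{j\in\Z}\g_j,\qquad \pi_0=\prod_{\alpha>0,\ (\alpha,x_0)=0}\alpha,
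\]
and let $W_0\subset W'$ be the Weyl groups of $\g_0\subset\g'$. The element $f$ is even in $\g'$, and its Springer representation there is $\Sigma=\C[W']\pi_0$.

\begin{lemma}\label{lem:hecke}
For $\lambda$ in the centre of $\g_0$,
\[
\sum_{(\beta,x_0)\in\Z_{>0}}(\beta,\lambda)\,s_\beta\pi_0=2(x_0,\lambda)\pi_0 .
\]
\end{lemma}
\begin{proof}
Consider the graded Hecke algebra of $\g'$, with relations $s_\alpha\lambda-s_\alpha(\lambda)s_\alpha=(\alpha,\lambda)$ for simple $\alpha$. It acts on the specialised $\C^\times$-equivariant homology of the Springer fibre of $f$ in $\g'$ \cite{L88}. Here $\h$ acts by Chern classes, and $W'$ acts on the span of the components by the Springer representation.

Let $v$ be the class of the component formed by the Borel subalgebras of the Jacobson-Morozov parabolic. It corresponds to $\pi_0\in\Sigma$. A character $\lambda$ of $\g_0$ gives a trivial line bundle on this component, and so acts on $v$ by its equivariant weight $(x_0,\lambda)$. The longest element $w_0\in W'$ sends $x_0$ to $-x_0$, whence $w_0v=\pm v$. Now apply to $v$ the relation
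$w_0\cdot w_0(\lambda)\cdot w_0=\lambda-\sum_{\beta}(\beta,\lambda)s_\beta$, where $\beta$ runs over the positive roots of $\g'$.
\end{proof}

Let $W_q\subset W'$ be generated by the $s_\alpha$ with $(\alpha,x_0)\in q\Z$. It is the integral Weyl group of $x_0/q$, and equals $\{w\in W\mid wx_0-x_0\in qQ\}$. The Macdonald representation $\sigma=\C[W_q]\pi_0$ is irreducible and special, and contains the sign character of $W_0$ exactly once. Put $\sigma'=\sigma\otimes\sgn$.

\begin{lemma}\label{lem:goldie}
The representation $\sigma'$ is special, and first occurs in $\C[\h]$ in degree $a(\dq\OO_f)$. This copy generates $\mathcal H_{\dq\OO_f}$ under $W$, and its elements do not all vanish at $x_0$.
\end{lemma}
\begin{proof}
Tensoring with $\sgn$ preserves special representations, except for $\phi_{512,11}$ in $E_7$ and $\phi_{4096,11}$, $\phi_{4096,26}$ in $E_8$. These belong to orbits that are not even, which settles $q=1$. If $q>1$, then $W_q$ is a proper subgroup in each simple factor of $\g'$ on which $f$ is nonzero. So an exception requires $\g'=E_8$, a factor $E_7$ in $W_q$, and $W_0$ of type $A_4+A_1$ or $A_4+2A_1$. No even weighted Dynkin diagram of $E_8$ has such a zero set.

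It follows that $\sigma'$ is the Goldie rank representation of the maximal ideal with infinitesimal character $x_0/q$ \cite[\S5]{BV}. Joseph's description of associated varieties \cite{J} gives the second assertion. The last holds because the Goldie rank polynomial is nonzero at $x_0/q$.
\end{proof}

\section{Characters of Quasi-Lisse Affine Vertex Algebras}\label{sec:char}

Let $\kappa=k+h^\vee=p/q$ with $\OO(p)$ distinguished. The integral Weyl group of $L_k(\g)$ is $\aW=W\ltimes pQ$, acting on $\h$. Let $\xi\in\aW\rho$ lie in the closed fundamental alcove. For $\nu\in\aW\xi$ let $w_\nu$ be the longest element sending $\xi$ to $\nu$. The module $\C[\aW\xi]$ has the Kazhdan-Lusztig basis $b_\mu=\sum_\nu P_{w_\nu,w_\mu}(1)e^\nu$. Let $N(\nu)$ be the coefficient of $b_\rho$ in $e^\nu$, and extend $N$ by zero to $\rho+Q$. The function $N$ is $W$-antiinvariant, and the character formula of \cite{KT} reads
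\begin{equation}\label{eq:KT}
\ch L_k(\g)=\sum_{\lambda\text{ regular dominant}}N(\lambda)\ch\mathbb V_\lambda,
\end{equation}
where $\mathbb V_\lambda$ is the Weyl module of highest weight $\lambda-\rho$.

For a two-sided cell $\cc$ of $\aW$, let $I_\cc\subset\C[\aW]$ be the ideal spanned by the elements $C'_w=\sum_yP_{y,w}(1)y$ with $w\leq_{LR}\cc$. We use the following facts.
\begin{itemize}
\item[(C1)] Two-sided cells correspond to nilpotent orbits, compatibly with the orders and with the function $a$. Finite cells correspond to distinguished orbits. If $E$ is a special representation of a finite parabolic subgroup, its cell lies in the cell of the orbit whose Springer representation is the truncated induction of $E$ to $W$ \cite{LC,Bez}.
\item[(C2)] Every left cell contains an element $w$ that is minimal in $Ww$ \cite{LX}.
\item[(C3)] If $\cc$ is finite, each left cell module in $\cc$ is a direct sum of pullbacks of simple modules over the asymptotic ring. Each summand has exactly one composition factor not killed by $I_\cc$. The eigenvalues of translations are roots of unity \cite[III, Theorem 3.4; IV, Theorem 4.2]{LC}.
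\item[(C4)] The two-sided cell of $w_\xi$ corresponds to $\OO(p)$ \cite[Theorem 4.2.1]{SYZ1}.
\end{itemize}
Let $\cc$ and $\Gamma$ be the two-sided cell and the left cell of $w_\xi$, and put
\[
\Pi=\prod_{\alpha>0,\ p\mid(\alpha,\rho)}\alpha .
\]
By (C1) and (C4), the cell $\cc$ is finite and $\Pi$ generates $\mathcal H_{\OO(p)}$.

A \emph{quasi-polynomial} on a coset of a lattice is a finite sum of polynomials times characters of finite order. Its \emph{mean part} is the polynomial that multiplies the trivial character. For $\OO(p)$ subregular, the function $N$ is computed explicitly in \cite{BKK}.

\begin{lemma}\label{lem:quasi}
The functional $N$ factors through the cell module of $\Gamma$, and is a quasi-polynomial. Its mean part $F$ on $\rho+pQ$ satisfies $\partial_gF=\Pi$ for some polynomial $g$.
\end{lemma}
\begin{proof}
By (C2), $\Gamma$ contains $w_\lambda$ for some regular dominant $\lambda$. The hyperplanes crossed by $w_\lambda$ are $(\alpha,\cdot)=jp$ with $\alpha>0$ and $0<jp\leq(\alpha,\lambda)$. They include those crossed by $w_\rho$. So $w_\rho$ is an initial segment of $w_\lambda$, and $a(w_\rho)\leq a(\cc)$. As $w_\rho\leq_Lw_\xi$, we get $w_\rho\in\Gamma$. The first sentence now follows from (C3).

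The number $(-1)^{\ell(w_\nu)-\ell(w_\rho)}N(\nu)$ is nonnegative, being a composition multiplicity of a standard perverse sheaf on a partial affine flag variety. Let $\nu=\rho+p\gamma$ be regular, with $\gamma\in Q$. Counting hyperplanes gives
\[
\ell(w_\nu)-\ell(w_\rho)\equiv2(\rho,\gamma)+\#\{\alpha>0\mid p\text{ divides }(\alpha,\rho),\ (\alpha,\nu)<0\}\pmod 2 .
\]
Hence $N\Pi\geq0$ on $\rho+pQ$, with strict inequality at $\rho$. If $F$ were zero, Poisson summation would give $\sum_{\nu\in\rho+pQ} N(\nu)\Pi(\nu)e^{-\epsilon|\nu|^2}\to0$ as $\epsilon\to0$. So $F\neq0$.

Finally, $F$ is antiinvariant under the reflections in the factors of $\Pi$. Its top term is thus $\Pi g$ with $g$ real and invariant under these reflections. Then $\partial_gF$ is nonzero, antiinvariant and of degree $\deg\Pi$, so it is a multiple of $\Pi$.
\end{proof}

Put $x=\kappa x_0$. The stabiliser of $x$ in $\aW$ is $W_q$, acting by $\nu\mapsto w(\nu-x)+x$. Let $e_\sigma\in\C[\aW]$ be the central idempotent of this subgroup attached to $\sigma$.

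\begin{thm}\label{thm:bounded}
We have $e_\sigma N\neq0$ if and only if $\OO(p)\subset\ov{\dq\OO_f}$. In that case $e_\sigma N$ is bounded if and only if $\OO(p)=\dq\OO_f$.
\end{thm}
\begin{proof}
Let $\cc'$ be the cell of $\dq\OO_f$. By (C1) and Lemma \ref{lem:goldie} we have $e_\sigma\in I_{\cc'}$. (With the basis $C'_w$, the cell of $\sigma'$ acts nontrivially on $\sigma$.) If $e_\sigma N\neq0$, then $I_{\cc'}$ does not kill the cell module of $\Gamma$. So $\cc\leq_{LR}\cc'$, which is the stated inclusion.

Suppose $\cc=\cc'$. In each summand in (C3) choose submodules $E_1\subset E_2$ such that $E_2/E_1$ is the factor not killed by $I_\cc$. Idempotents of $I_\cc$ kill $E_1$ and the quotient by $E_2$. The vector $e^\xi$ is fixed by an idempotent multiple of $C'_{w_\xi}$, so its component lies in $E_2$. Hence $e_\sigma we^\xi$ depends only on the images of $we^\xi$ in the modules $E_2/E_1$. These modules are simple, so $\aW$ acts on them through a finite group. Thus $e_\sigma N$ takes finitely many values.

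Now suppose only that $\OO(p)\subset\ov{\dq\OO_f}$, and write $a=a(\OO(p))$ and $b=a(\dq\OO_f)$. For $w\in W$, the mean part of $e_\sigma N$ on $w\rho+pQ$ is a nonzero multiple of
\begin{equation}\label{eq:mean}
\sum_{u\in W_q}\tr_{\sigma'}(u)\,(wF)(\nu-x+ux).
\end{equation}
By Lemma \ref{lem:quasi}, some constant coefficient operator turns \eqref{eq:mean} into the same sum with $\Pi$ in place of $F$. By Lemma \ref{lem:goldie}, the first nonzero moment $\varpi$ of the measure $\sum_u\tr_{\sigma'}(u)\delta_{ux}$ has degree $b$ and lies in $\mathcal H_{\dq\OO_f}$. The degree $a-b$ part of the new sum is therefore a nonzero multiple of $\partial_\varpi(w\Pi)$. By Lemma \ref{lem:derivative} this is nonzero for some $w$. So $e_\sigma N\neq0$, and it is unbounded if $a>b$.
\end{proof}

\section{Simplicity of the Drinfeld-Sokolov Reduction}\label{sec:simple}

The BRST complex of $V^k(\g)$ has a quasi-isomorphic subcomplex $C_-$ \cite{KW04}. It is freely generated by currents for $\g_{\leq0}$, neutral fields for $\g_{1/2}$, and ghosts $\varphi^\alpha$ of weight $(\alpha,x_0)>0$. Its cocycles of ghost number zero form $\W^k=\W^k(\g,f)$. This algebra is freely generated by fields $J_i$ of weights $\Delta_i$, where the numbers $2\Delta_i-1$ are the dimensions of the simple $\mathfrak{sl}_2$-summands of $\g$. The functor $H_f$ is exact on graded $\g[t]$-integrable modules \cite{A15}. It sends the Weyl module with top $E$ in degree $d$ to a module of character $\qq^d\chi_E(\qq^{-x_0})\ch\W^k$.

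The next statement was conjectured in \cite{KRW,KW08}. We need it as a tool, and include a proof for lack of a reference in this generality. We compare the zeros of a determinant with its degree, a classical method used for minimal $\W$-algebras in \cite{KW04,GK}.

\begin{prop}\label{prop:simple}
If $k\neq-h^\vee$ and $H_f(L_k(\g))\neq0$, then $H_f(L_k(\g))=\W_k(\g,f)$.
\end{prop}
\begin{proof}
Treat $k$ as a variable. In weight $n$, apply the PBW monomials in the modes $(J_i)_l$, $l\geq\Delta_i$, to the PBW basis of $\W^k$. This gives a square matrix over $\C[k]$. Its determinant $\det_n$ agrees up to sign with that of the invariant form. It is nonzero because $\W^k$ is simple for generic $k$ \cite{CL}.

\emph{Step 1: the degree.} Filter $C_-$ by giving degree $1$ to $k$, and degree $\Delta-\frac12$ to each generator of weight $\Delta$ and to its derivatives. All products and the differential respect this filtration. So the recursive construction of \cite{KW04} yields $J_i$ over $\C[k]$ of degree at most $\Delta_i-\frac12$. Therefore, coefficientwise,
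\begin{equation}\label{eq:upper}
\sum_n\deg({\det}_n)\qq^n\leq T\ch\W^k,\qquad T=\sum_i\sum_{l\in\Delta_i+\Z_{\geq0}}(2\Delta_i-1)\frac{\qq^l}{1-\qq^l}.
\end{equation}

\emph{Step 2: the zeros.} Fix $k_0$ and put $\epsilon=k-k_0$. Let $V(j)\subset V^k(\g)$ consist of the vectors all of whose Shapovalov pairings are divisible by $\epsilon^j$. Its image $V^j=V(j)/\epsilon V(j-1)$ at $k_0$ is the Jantzen filtration. Let $j_0$ be maximal with $H_f(V^{j_0})=\W^{k_0}$. By exactness, for $j\geq j_0$ the ideal $H_f(V(j))$ has weight zero part $\epsilon^{j-j_0}\C[k]$. So the $m$-th Jantzen subspace of our matrix contains $H_f(V^{j_0+m})_n$, and
\begin{equation}\label{eq:lower}
\operatorname{ord}_{k_0}{\det}_n\geq\sum_{j>j_0}\dim H_f(V^j)_n .
\end{equation}
Suppose equality holds for all $n$. Then the kernel of the matrix at $k_0$, which contains the maximal ideal, equals $H_f(V^{j_0+1})$. If $H_f(L_{k_0}(\g))\neq0$ then $j_0=0$, and the proposition follows. It remains to show that the right sides of \eqref{eq:lower}, summed over $k_0$, reach the bound \eqref{eq:upper}.

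\emph{Step 3: the count.} The sum formula \cite{GK} states that
\[
\sum_{j\geq1}\ch V^j=\ch V^{k_0}(\g)\sum\qq^{mn}\chi_{-m\alpha}.
\]
Here $\chi_\lambda$ is given by Weyl's formula. The sum is over $m,n\geq1$ and the weights $\alpha$ of $\g$, with multiplicity, such that $(\rho,\alpha)+n(k_0+h^\vee)=m(\alpha,\alpha)/2$.

Apply $H_f$ and sum over $k_0+h^\vee\leq K$, for a large integer $K$. The result is $T_K\ch\W^k$, where $T_K$ has no negative powers of $\qq$ and has constant term $\sum j_0$. Put $A(y)=\sum_w\sgn(w)\qq^{-(w\rho,y)}$. Summing the geometric series in $m$ gives
\[
T_K=\lim_{y\to x_0}\sum_{n\geq1}\sum_\beta\frac{1}{1-z}\left(z-z^{Kn+1}\frac{A(y-u\beta)}{A(y)}\right),\qquad u=n+(\beta,y),\quad z=\qq^u,
\]
where $\beta$ runs over the weights of $\g$ and the second term is omitted for $\beta=0$. Group the terms by $n$ and $j=(\beta,x_0)$. Near $x_0$ each group is $W_0$-invariant with at most simple poles on the walls of $W_0$, so it is regular.

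If $n+j\neq0$, the second terms contribute $\qq^{Kn(n+j)}$ times a polynomial in $K$ with coefficients rational in $\qq^{1/2}$. Those with $n+j>0$ disappear as $K\to\infty$. Those with $n+j<0$ must cancel, since $T_K$ has no negative powers.

For $n+j=0$ write $y=x_0+y'$ and $A(y)=\pi_0(y')A_1(y)$, so that $y-u\beta=x_0+s_\beta y'$. Expand to first order in $y'$. The term of degree $-1$ vanishes by regularity. Up to a constant independent of $\qq$, what remains is
\[
-\frac1{\log\qq}\sum_{(\beta,x_0)\in\Z_{<0}}\frac{s_\beta\pi_0}{\pi_0}\,\bigl(\beta,\nabla\log A_1(x_0)\bigr).
\]
We have
\[
\nabla\log A_1(x_0)=-\log\qq\sum_{(\alpha,x_0)>0}\Bigl(\frac12+\frac{\qq^{(\alpha,x_0)}}{1-\qq^{(\alpha,x_0)}}\Bigr)\alpha,
\]
which is central in $\g_0$. By Lemma \ref{lem:hecke} the contribution is a constant plus $-\sum_{l>0}2l\dim\g_l\,\qq^l/(1-\qq^l)$.

Finally use $z/(1-z)=-1-z^{-1}/(1-z^{-1})$ when $n+j<0$. As $K\to\infty$, the nonconstant part of $T_K$ tends to
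\[
\sum_{l>0}\Bigl(\sum_{j\in l+\Z,\ -l\leq j<l}\dim\g_j-2l\dim\g_l\Bigr)\frac{\qq^l}{1-\qq^l}.
\]
The $i$-th $\mathfrak{sl}_2$-summand contributes $2\Delta_i-1$ to the bracket if $l\in\Delta_i+\Z_{\geq0}$, and $0$ otherwise. So the limit is $T$.
\end{proof}

\section{Traces on Zhu Algebras of $\W$-Algebras}

Setting the currents of $\g_{<0}$ to zero defines the Miura map $\W^k\to V(\g_0)\otimes\Phi$ \cite{KW04}. Here $V(\g_0)$ is the affine vertex algebra of $\g_0$ at shifted level $\kappa$, and $\Phi$ is generated by the neutral fields.

Let $B$ be the Zhu algebra of $\W^k$. The Zhu functor commutes with reduction, and only the generators of integer weight survive. So $B$ is the finite $W$-algebra $U(\g',f)$ \cite{DK,Gen}. The induced map $B\to U(\g_0)$ is its Miura map, up to a shift by a character of $\g_0$. The centre $\mathcal Z$ of $B$ is that of $U(\g')$.

Suppose $v+x-\rho$ is dominant integral for $\g_0$. Let $E_v$ be the simple $\g_0$-module with this highest weight, regarded as a $B$-module. For $b\in B$ the function
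\[
\phi_b(v)=\tr_{E_v}b
\]
extends to a $W_0$-antiinvariant polynomial on $\h$, and $\phi_1$ is a nonzero multiple of $\pi_0$. The conformal vector $\omega$ acts on $E_v$ by $(|v|^2-|\rho-x|^2)/2\kappa$. In the coordinate $v$ we therefore have $\mathcal Z=\C[\h]^{W'}$.

Let $\mathbf e\in\C[W']$ act on $\Sigma$ as the orthogonal projection onto $\C\pi_0$, and as zero on the other irreducible representations. Then $\mathcal P=\mathbf e\,\C[\h]\cong\operatorname{Hom}_{W'}(\Sigma,\C[\h])$ is a free $\mathcal Z$-module of rank $\dim\Sigma$.

Let $G^\natural$ be the centraliser of the $\mathfrak{sl}_2$-triple in the adjoint group of $\g'$, and put $M=(B/[B,B])^{G^\natural}$. The map $\phi$ is $G^\natural$-invariant, so it factors through the projection to $M$. By Etingof and Schedler \cite{ES}, $B/[B,B]$ is finitely generated over $\mathcal Z$. Its generic fibre is the top cohomology of a smooth fibre of the Slodowy slice, that is, of the Springer fibre. Hence $M$ is finitely generated of rank $\dim\Sigma$.

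Let $V$ be a finite dimensional semisimple $\g'$-module. Under Skryabin's equivalence, $V\otimes-$ is given by a $B$-bimodule that is free of rank $\dim V$ on the right \cite{Goo}. The matrix trace of $B\to\operatorname{Mat}_{\dim V}(B)$ defines an operator $\theta_V$ on $M$, and hence on invariant traces. Now $E_v$ is the space of Whittaker vectors of a parabolically coinduced module. Tensoring the latter with $V$ gives
\begin{equation}\label{eq:shift}
\phi_{\theta_Vb}(v)=\sum_\lambda\dim V_\lambda\;\phi_b(v+\lambda).
\end{equation}
Let $M_1\subset M$ be the subspace generated from $1$ by $\mathcal Z$ and the operators $\theta_V$.

\begin{lemma}\label{lem:cyclic}
There is $0\neq z_0\in\mathcal Z$ with $z_0M\subset M_1$ and $z_0\mathcal P\subset\phi(B)\subset\mathcal P$.
\end{lemma}
\begin{proof}
By \eqref{eq:shift}, $\phi(M_1)\subset\mathcal P$. We claim that it has full rank. Choose $v$ so that the points $v+\lambda$, $\lambda\in P$, are pairwise non-conjugate. If the rank were smaller, there would be $0\neq\pi\in\Sigma$ with $\psi(\pi)(v)=0$ for all $\psi\in\phi(M_1)\subset\operatorname{Hom}_{W'}(\Sigma,\C[\h])$. In particular
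\[
\sum_\lambda\dim V_\lambda\;z(v+\lambda)\pi(v+\lambda)=0\quad\text{for all $V$ and all $z\in\mathcal Z$}.
\]
Then $\pi$ vanishes on $v+P$, a contradiction. So $M/M_1$ and $\mathcal P/\phi(M_1)$ are finitely generated torsion modules. Since $\C[\h]/\mathcal P$ is torsion free, $\phi(B)\subset\mathcal P$.
\end{proof}

Call a trace on $B$ \emph{finite} if it factors through a finite dimensional quotient algebra. Call it \emph{ordinary} if it is a linear combination of characters of finite dimensional modules.

\begin{thm}\label{thm:ordinary}
Let $t(b)=\sum_ic_i\phi_b(v_i)$, for finitely many $c_i\in\C$ and $v_i\in\h$. If $t$ is finite, then it is ordinary.
\end{thm}
\begin{proof}
For a finite trace $t'$, let $t'_{\rm ss}$ be the ordinary trace that agrees with it on the idempotents of finite dimensional quotients. The two then agree on idempotent matrices as well. So $t'\mapsto t'_{\rm ss}$ commutes with each $\theta_V$ and with projection to a generalised central character, and it preserves the value at $1$.

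The traces of the form in the statement make up a space stable under $\mathcal Z$ and all $\theta_V$, on which $\mathcal Z$ acts semisimply. The same holds for ordinary traces. Hence $(\Theta t)_{\rm ss}=\Theta t_{\rm ss}$ for every word $\Theta$ in these operators. Evaluating at $1$, we see that the $G^\natural$-invariant trace $t-t_{\rm ss}$ vanishes on $M_1$.

Let $\delta$ be a component of $t-t_{\rm ss}$ with a given central character. Translate it out of the walls, to a regular central character at which $z_0\neq0$. This is possible because such characters are Zariski dense. The translate vanishes on $M_1\supset z_0M$, so it is zero. Translation out of the walls and back is a direct sum of copies of the identity functor \cite{BG}. Therefore $\delta=0$.
\end{proof}

\section{Modular Transformations of Trace Functions}

Now put $\qq=e^{2\pi i\tau}$. All insertions $u$ have integer weight. The \emph{signed trace function} of a module of lowest weight $h$ is the trace of $(-1)^{2(L_0-h)}u_0\qq^{L_0-c/24}$. We write $(SZ)(u,\tau)=Z(\tau^{-L_{[0]}}u,-1/\tau)$.

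The Verma module of a $B$-module $E$ is freely spanned by PBW monomials applied to $E$. So there are elements $b_n(u)\in B/[B,B]$, with $b_0(u)=[u]$, such that its signed trace function is $Z_{\tr_E}$, where
\[
Z_t(u,\tau)=\sum_{n\in\frac12\Z_{\geq0}}(-1)^{2n}\,t\bigl(b_n(u)\,\qq^{\omega+n-c/24}\bigr).
\]
This series makes sense for any trace $t$ on which $\omega$ acts locally finitely. It may then involve powers of $\tau$.

Let $F_v$ be the Weyl module of $V(\g_0)$ with top $E_v$, tensored with $\Phi$, and let $Z_v$ be its signed trace function. By Zhu's recursion \cite{Zhu}, $Z_v(u,\tau)$ is a polynomial in $v$ times $\qq^{|v|^2/2\kappa}$. This defines $Z_v$ for all $v\in\h$.

\begin{lemma}\label{lem:Zv}
For $u\in\W^k$ we have $Z_v=Z_t$ with $t(b)=\phi_b(v)$. Moreover there is a constant $C\neq0$ such that
\[
SZ_v=C\int_{\h_{\mathbb R}}e^{-2\pi i(v,v')/\kappa}Z_{v'}\,dv' .
\]
\end{lemma}
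\begin{proof}
For the first claim it suffices to show that, in each degree, the map from the Verma module of $E_v$ to $F_v$ is bijective for a Zariski dense set of $v$. Let $s$ be generic in the centre of $\g_0$. Since $\ad s$ is invertible on $\g_{>0}$, the classical Miura map from $f+\g_{-1/2}+\g_0$ to the Slodowy slice is \'etale at $f+s$. Replace $v$ by $v+Rs$ and let $R\to\infty$. After rescaling, the negative modes of the $J_i$ of half-integer weight tend to a basis of those of the neutral fields. The negative modes of the other $J_i$ tend to a basis of those of the currents, plus operators on $\Phi$. The limiting map is bijective by PBW, which proves the claim.

For the second claim we treat the two tensor factors separately. By Wick's theorem, $S$ multiplies the signed trace function of $\Phi$ by a constant. On $V(\g_0)$, the conformal vector differs from the Sugawara vector by the derivative of a central current. This only shifts zero modes, and the coordinate $v$ accounts for the shift.

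Both sides of the formula satisfy Zhu's relations for genus one functions. A solution of these relations is determined by its values on the vectors $h[-1]^n\mathbf 1$, $h\in\h$, because the $h^n$ span the $\g_0$-coinvariants of $S(\g_0)$. By Zhu's recursion, the generating function of these values is the character
\[
R_0(\tau,h)^{-1}\sum_{w\in W_0}\sgn(w)e^{2\pi i(wv,h)}\qq^{|v|^2/2\kappa},
\]
multiplied by the exponential in $E_2(\tau)$ that cancels its index. Here $R_0$ is the Weyl-Kac denominator of $\g_0$, a Jacobi form of weight $\frac12\dim\h$. The claim is now the formula for the Fourier transform of a Gaussian.
\end{proof}

For a tempered distribution $D$ on $\h_{\mathbb R}$ put $Z[D]=\langle D,Z_v\rangle$. By Lemma \ref{lem:Zv}, $SZ[D]=Z[\widehat D]$ for a suitably normalised Fourier transform. By Lemma \ref{lem:cyclic}, $Z[D]=Z[\mathbf eD]$.

Return to the setting of Section \ref{sec:char} and define
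\[
D=\frac1{|W_0|}\,\mathbf e\sum_{\nu\in\rho+Q}(-1)^{2(\nu-\rho,x_0)}N(\nu)\,\delta_{\nu-x}.
\]

\begin{prop}\label{prop:trace}
The signed trace function of $H_f(L_k(\g))$ is $Z[D]$. The distribution $D$ is zero, respectively has bounded coefficients, if and only if $e_\sigma N$ is zero, respectively bounded.
\end{prop}
\begin{proof}
The decomposition of \cite{KW04} applies to Weyl modules as well. Thus $H_f(\mathbb V_\lambda)$ is computed by the complex that $C_-$ generates from the top $E$ of $\mathbb V_\lambda$. This complex has finite dimensional weight spaces, so we may take supertraces on it. Terms of $u$ containing a current of $\g_{<0}$ lower the $x_0$-charge, so only the Miura image of $u$ contributes.

In the supercharacter, the currents of $\g_{<0}$ cancel the derivatives of the ghosts. What is left is induced from $E\otimes\Lambda(\g_{>0}^*)$. By Weyl's formula its class is $\sum_w\sgn(w)[F_{w\lambda-x}]$, summed over the $w\in W$ with $w\lambda$ dominant for $\g_0$. For $\nu\in\aW\rho$, the lowest weight of $F_{\nu-x}$ is congruent to $(\nu-\rho,x_0)$ modulo $\Z$. The first claim now follows from \eqref{eq:KT} and exactness.

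The sign in the definition of $D$ is invariant under $W_q$. An element of $W'$ preserves $\rho-x+Q$ exactly when it lies in $W_q$. Since $N$ is $W_0$-antiinvariant, the restriction of $D$ to this coset is a nonzero multiple of $e_\sigma N$, up to that sign. Conversely $\mathbf e=\mathbf e\,e_\sigma$, so $D$ is a finite combination of $W'$-translates of this restriction.
\end{proof}

By Lemma \ref{lem:quasi}, $D$ is a quasi-polynomial on finitely many rational cosets of $Q$. So $\widehat D$ has discrete support and is periodic under a lattice. It is a measure if and only if $D$ has bounded coefficients.

Let $D'$ be $D$ or $\widehat D$, and let $D'_r$ be its part on the sphere $|v|^2=r$. Then
\begin{equation}\label{eq:expand}
Z[D']=\sum_rZ_{t_r},\qquad t_r(b)=\langle D'_r,\phi_b\rangle .
\end{equation}

\begin{cor}\label{cor:support}
We have $f\in X_k$ if and only if $\OO(p)\subset\ov{\dq\OO_f}$.
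\end{cor}
\begin{proof}
We know that $f\in X_k$ exactly when $Z[D]\neq0$. If $Z[D]=0$, then all $t_r$ in \eqref{eq:expand} vanish, by induction on $r$. Lemma \ref{lem:cyclic} gives $z_0D=0$, and so the quasi-polynomial $D$ is zero. Now apply Proposition \ref{prop:trace} and Theorem \ref{thm:bounded}.
\end{proof}

\section{Rationality of Lisse $\W$-Algebras}

Assume that $\OO_f$ is open in $X_k$, so that $\W=\W_k(\g,f)$ is lisse. Write $\W=\W^0\oplus\W^1$ for its parts of integer and half-integer weight. By Propositions \ref{prop:simple} and \ref{prop:trace}, the signed trace function of $\W$ is $Z[D]$. From now on $t_r$ denotes the traces in \eqref{eq:expand} for $D'=\widehat D$.

\begin{lemma}\label{lem:induction}
Suppose that the Zhu algebra $A(\W)$ is semisimple, or that $\widehat D$ is a measure. Then every $t_r$ is ordinary, and $SZ[D]$ is a linear combination of signed trace functions of simple $\W$-modules.
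\end{lemma}
\begin{proof}
By inverting the composition multiplicities of Verma modules, the signed trace function of a simple module can be written $\sum_rZ_{t'_r}$ with every $t'_r$ ordinary. Suppose we have subtracted from $SZ[D]$ a combination of such functions for simple $\W$-modules, so that the remainder has no terms below $r$. Its trace at $r$ is $t_r+t'$ with $t'$ ordinary.

The remainder vanishes on the kernel of $\W^k\to\W$. So $t_r+t'$ factors through the finite dimensional algebra $A(\W)$. If $A(\W)$ is semisimple, then $t_r+t'$ is ordinary. If $\widehat D$ is a measure, then $t_r$ is finite, and is ordinary by Theorem \ref{thm:ordinary}. In both cases $t_r+t'$ is a combination of characters of simple $A(\W)$-modules, and we can continue. There are finitely many simple $\W$-modules, so the remainder is eventually zero.
\end{proof}

The next lemma is close to the criterion of \cite{WY}. We give the form needed for half-integer weights.

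\begin{lemma}\label{lem:criterion}
If $SZ[D]$ is a linear combination of signed trace functions of simple $\W$-modules, then $\W$ is rational.
\end{lemma}
\begin{proof}
The vertex operator algebra $\W^0$ is simple, self-dual, lisse and of CFT type, and its rationality implies that of $\W$ (see \cite{M21}). Its module category is a factorizable finite ribbon category \cite[Theorem 1.3]{M26}. Such a category is semisimple if its complexified Grothendieck ring $K$ is semisimple \cite{GR}. Since $K$ is commutative, it suffices to show that a nilpotent $X\in K$ is zero.

Write $\ch_Y$ for the trace function of $Y\in K$. It determines $Y$. Natural endomorphisms of the identity functor act on pseudo-trace functions by insertion. This is well defined, because such a function determines the underlying symmetric linear form \cite{Miy,GZ}. Open Hopf links give an algebra map $Y\mapsto h_Y$ from $K$ to these endomorphisms, and McRae \cite{M21} proved
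\[
S\ch_Y=h_Y\cdot S\ch_{\W^0}.
\]
We have $Z[D]=\ch_{1-[\W^1]}$. The endomorphism $h_X$ is nilpotent, so it kills ordinary trace functions. Hence $S\ch_{X(1-[\W^1])}=h_X\cdot SZ[D]=0$. That is, $X(1-[\W^1])=0$ for every nilpotent $X$.

The element $f$ is even in its Bala-Carter Levi subalgebra. So there is $\gamma$ in the centre of that subalgebra such that $\ad(x_0+\gamma)$ has integer eigenvalues. Let $\gamma_0$ be the zero mode of the corresponding current in $\W^0$. Then $e^{2\pi i\gamma_0}$ equals $1$ on $\W^0$ and $-1$ on $\W^1$, and it is a tensor automorphism of the identity functor. Multiplying each simple class by its eigenvalue gives an automorphism of $K$ that sends $[\W^1]$ to $-[\W^1]$. Therefore $X(1+[\W^1])=0$ too, and $X=0$.
\end{proof}

\begin{thm}\label{thm:main}
The following are equivalent: \textup{(1)} $\W$ is rational; \textup{(2)} $A(\W)$ is semisimple; \textup{(3)} $\dq\OO_f=\OO(p)$.
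\end{thm}
\begin{proof}
By Theorem \ref{thm:bounded} and Proposition \ref{prop:trace}, condition (3) says that $\widehat D$ is a measure. So (3) implies (1) by Lemmas \ref{lem:induction} and \ref{lem:criterion}. That (1) implies (2) is standard.

Assume (2). By Lemma \ref{lem:induction} each $t_r$ is ordinary, so $\omega$ acts on it by a scalar. By Lemma \ref{lem:cyclic},
\[
z_0\cdot(|v|^2-r)\,\widehat D_r=0 .
\]
Let $\partial_g\delta_y$ be the part of $\widehat D$ at a point $y$. The same $g$ occurs at every point of $y+\Lambda$, where $\Lambda$ is the period lattice. Comparing terms of highest order, we see that the top homogeneous part of $g$ has zero derivative in the direction $y'$, for each $y'\in y+\Lambda$ with $z_0(y')\neq0$. These directions span $\h$, so $g$ is constant. Thus $\widehat D$ is a measure.
\end{proof}

\section{Integer Levels and Subregular $\W$-Algebras}\label{sec:examples}

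\begin{thm}\label{thm:integer}
Let $k=p-h^\vee$ with $\OO(p)$ distinguished. Then $\OO_f$ is open in $X_k$ exactly when $\OO_f=\mathbf d^{(1)}\OO(p)$, and in this case $\W_k(\g,f)$ is rational and lisse.
\end{thm}
\begin{proof}
The map $\mathbf d=\mathbf d^{(1)}$ is Barbasch-Vogan duality \cite{BV}. It reverses the closure order, and $\mathbf d^2\OO\geq\OO$ with equality for special $\OO$. Hence $\OO(p)\leq\mathbf d\OO$ if and only if $\OO\leq\mathbf d\OO(p)$, and Corollary \ref{cor:support} gives the first claim. Distinguished orbits are special, so $\mathbf d\OO_f=\OO(p)$ and Theorem \ref{thm:main} applies.
\end{proof}

The first claim agrees with the prediction of \cite{SYZ1}.

We close with some fractional levels. Note that $a(\OO(p))$ is the number of positive roots of height divisible by $p$. Also $\dq$ sends the principal orbit to $\OO(q)$ \cite{SYZ2}.

Let $\g=E_8$ and let $f$ be subregular, so that $W_0$ has type $A_1$. For $20\leq q\leq23$ the group $W_q$ has type $2A_1$ and $\sigma'=\mathrm{triv}\boxtimes\sgn$. For $q=19$ it has type $A_2$ and $\sigma'$ is the reflection representation. In each case $\sigma'$ first occurs in degree $1$, so $\dq\OO_f$ is subregular. On the other hand, $a(\OO(m))$ equals $1$ for $24\leq m\leq29$, equals $2$ for $20\leq m\leq23$, and equals $3$ for $m=19$. Corollary \ref{cor:support} and Theorem \ref{thm:main} now give the following.

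\begin{cor}
The algebra $\W_{-30+p/q}(E_8,f_{\rm subreg})$ is rational and lisse for coprime $p,q$ with $24\leq p\leq29$ and $19\leq q\leq23$. It is lisse and not rational for $20\leq p\leq23$ and $q=19$.
\end{cor}

\end{document}
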